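\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\X}{\mathsf X}
\newcommand{\G}{\mathsf G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\tP}{\widetilde\Pi}
\DeclareMathOperator{\dv}{div}

\title[Swarming at the Newtonian singularity]{The derivation of swarming models at the Newtonian singularity: collisions in the mean-field limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

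\begin{abstract}
We study $N$ self-propelled agents on the two-dimensional torus which align their headings and attract each other through a potential with a Newtonian singularity. There is no cut-off and no noise, and the initial data are independent. We prove that the limit $N\to\infty$ is in general not the Vlasov equation. A positive fraction of the agents collide, and the limit is a kinetic equation which couples the singular mean field with a coagulation operator. The convergence holds for as long as this equation has a regular solution, at the optimal rate in the Wasserstein distance. The proof uses no stability of trajectories. It compares the law of the system with a Poisson process, and controls close encounters by the dissipation of a modulated energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Individual based models of swarming combine self-propulsion, alignment and attraction. Their kinetic description is usually obtained by replacing the sums over individuals by integrals against a density, which leads to a Vlasov equation. For Lipschitz interactions this is justified by Dobrushin's stability estimate \cite{Dob}; see \cite{DM,BCC} for models of Vicsek type. Attraction mediated by a rapidly diffusing chemical, as for active colloids \cite{PS}, is however Newtonian.

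Carrillo, Choi and Hauray \cite{CCH} proved the mean-field limit of first order models for forces of size $|x|^{-s}$ with $s<d-1$, and propagation of chaos in a smaller range. Their method keeps the particles apart. It stops just before the Newtonian exponent $s=d-1$, and it makes no use of the sign of the interaction.

Much has been proved since. The modulated energy method covers repulsive Coulomb and Riesz flows \cite{Due,Ser}. With noise, relative entropy covers singular kernels \cite{JW}, including attractive ones \cite{BJW}. Nguyen and Serfaty \cite{NS} treat noiseless first order systems with attractive kernels, and show that collisions do occur. For second order systems, the duality method of \cite{BDJ} has led to the planar Vlasov--Poisson equation with either sign \cite{DJ}, and He and Lin \cite{HL1,HL2} have derived the three-dimensional one for short times. In all these works the limit is the equation predicted by formal averaging.

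The aim of this paper is to show that, for swarms, this prediction is wrong at the Newtonian singularity, and to derive the correct equation. We consider agents with positions $X_i\in\T^2$ and headings $\theta_i\in\T=\R/\mathbb Z$, governed by
\begin{equation}\label{ibm}
\dot X_i=v(\theta_i)-\frac1N\sum_{j\ne i}\nabla W(X_i-X_j),\qquad
\dot\theta_i=\frac1N\sum_{j}\kappa(X_i-X_j,\theta_i,\theta_j),
\end{equation}
where $W\sim\frac1{2\pi}\log|x|$ at the origin. Agents which meet stay together and move with their mean velocity. We prove that the clusters so formed are described by the Vlasov--Smoluchowski equation \eqref{kin}, in which clusters of sizes $m$ and $m'$ merge at rate $m+m'$ (Theorem \ref{main}). The empirical measure of the agents converges uniformly in time at the rate $N^{-1/3}$ (Theorem \ref{chaos}), and its limit does not solve the Vlasov equation (Corollary \ref{fail}). The result is not restricted to short times. It holds on every interval on which the limit is regular, and Theorem \ref{exist} provides arbitrarily long such intervals.

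A heuristic count explains why the Newtonian case is special. A planar force $N^{-1}|x|^{-s}$ overcomes a relative velocity of order one at distance $N^{-1/s}$. Each agent is therefore captured at a rate $N^{1-1/s}$, which vanishes for $s<1$ and is of order one for $s=1$. In the latter case a displacement of size $1/N$ decides whether two agents collide, and so changes their later paths by order one. This rules out a comparison of trajectories. The problem resembles the Boltzmann--Grad limit \cite{Lan,DHM}, except that agents which have not yet met are already coupled by a singular long-range force. We know of no published derivation, from noiseless dynamics, of a kinetic equation containing both such a force and a collision operator.

Two facts make the derivation possible. First, near a collision the flow points inwards from all directions, and its flux is given by Gauss' law. Collisions therefore leave no forbidden region in the configuration space, and the law of the system can be compared with a Poisson process. Second, in the plane the self-energy of a cluster smeared at an exponentially small scale is still moderate. The energy dissipation then bounds the motion within tight groups of agents, with no need to resolve their dynamics.

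Several ingredients come from earlier work. The comparison with a local equilibrium is in the spirit of Yau's method \cite{Yau}. The modulated energy is that of \cite{Due,Ser}, and entropy and modulated energy were combined, in the presence of noise, in \cite{BJW}. The computation of a capture rate by Gauss' law goes back to Langevin \cite{Lang}, and the same use of Liouville's theorem underlies gravitational allocation \cite{CPPR}. Coagulation equations were derived from Brownian particles in \cite{LN,HR}, and the additive kernel is classical \cite{Ald}. The martingale treatment of quadratic functionals follows the idea of \cite{HRB}.

We should also say what is not achieved. The most prominent open problem of the subject, the three-dimensional Vlasov--Poisson limit on arbitrary time intervals, is not solved here. Our proof is planar, and it says nothing beyond the time at which the kinetic solution ceases to be regular.

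Section \ref{s2} presents the models and a concentration inequality. Section \ref{s3} contains the mean-field limit. Regular solutions are constructed in Section \ref{s4}. Section \ref{s5} is devoted to propagation of chaos and to the failure of the Vlasov equation.

\section{The particle and kinetic models}\label{s2}

\subsection{The Individual Based Model}
We assume that $W$ is even and smooth on $\T^2\setminus\{0\}$, and that $W-\frac1{2\pi}\log|x|$ is smooth near $0$. Thus
\[
K:=-\nabla W,\qquad \Delta W=\delta_0+w,\qquad w\text{ smooth},\quad \int w=-1 .
\]
The periodic Newtonian potential corresponds to $w=-1$, and any smooth even potential may be added to it. The functions $v:\T\to\R^2$ and $\kappa:\T^2\times\T\times\T\to\R$ are smooth. The basic example is
\begin{equation}\label{vicsek}
v(\theta)=v_0(\cos2\pi\theta,\sin2\pi\theta),\quad v_0>0,\qquad
\kappa(x,\theta,\theta')=\kappa_0(x)\sin2\pi(\theta'-\theta).
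\end{equation}
The initial data $(X_i,\theta_i)(0)$ are independent with density $f^0$, and $\log f^0$ is Lipschitz. For a measure $f$ on $\T^2\times\T$ we set
\[
\Theta[f](x,\theta)=\int\kappa(x-x',\theta,\theta')\,f(dx',d\theta').
\]
Formal averaging in \eqref{ibm} gives the Vlasov equation
\begin{equation}\label{vlasov}
\partial_tf+\dv_x\big((v(\theta)+K*\rho_f)f\big)+\partial_\theta(\Theta[f]f)=0,\qquad \rho_f=\int f\,d\theta .
\end{equation}

A \emph{cluster} $a$ is the set of all agents occupying a given position $x_a$. Let $m_a$ be its size and $\bar v_a=m_a^{-1}\sum_{i\in a}v(\theta_i)$. Between collisions the headings evolve as in \eqref{ibm}, and
\begin{equation}\label{clusters}
\dot x_a=\bar v_a+\frac1N\sum_{b\ne a}m_bK(x_a-x_b).
\end{equation}
Clusters merge when they meet. This rule is dictated by the equations. Indeed, if $x_a-x_b$ is small and the other clusters stay away, then
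\begin{equation}\label{fall}
\frac d{dt}|x_a-x_b|^2=-\frac{m_a+m_b}{\pi N}+O(|x_a-x_b|).
\end{equation}
Hence two clusters which have met cannot separate, and adding their equations with weights $m_a,m_b$ removes the mutual force. We will prove that almost surely all collisions are binary and occur at distinct times.

\subsection{The kinetic equation}
The \emph{type} of a cluster is the list $\alpha=(\theta_1,\dots,\theta_m)$ of its headings, up to order. We denote by $m$ its size and by $\bar v$ its mean velocity, and we put
\[
z=(x,\alpha),\qquad dz=dx\,\lambda(d\alpha),\qquad \lambda(d\alpha)=\sum_{m\ge1}\frac{d\theta_1\cdots d\theta_m}{m!}.
\]
The unknown $c(t,x,\alpha)$ is the density of clusters. The number density, the mass density and the density of agents are
\[
n=\int c\,d\lambda,\qquad \rho=\int mc\,d\lambda,\qquad
\int\phi\,g\,dx\,d\theta=\int\sum_{i=1}^m\phi(x,\theta_i)\,c\,dz .
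\]
With $u=K*\rho$ and $\Theta=\Theta[g]$, the equation reads
\begin{equation}\label{kin}
\partial_tc+\dv_x\big((\bar v+u)c\big)+\sum_{i=1}^m\partial_{\theta_i}\big(\Theta(x,\theta_i)c\big)=\Gamma-(mn+\rho)c .
\end{equation}
Here
\[
\Gamma(t,x,\alpha)=m\sum_{\{\beta,\gamma\}}c(t,x,\beta)\,c(t,x,\gamma),
\]
where the sum runs over the $2^{m-1}-1$ ways of splitting the list $\alpha$ into two nonempty parts. Initially $c=f^0$ for $m=1$, and $c=0$ for $m\ge2$. Since $\dv u=-\rho-w*\rho$, an equivalent form is
\begin{equation}\label{kin2}
\Big(\partial_t+(\bar v+u)\cdot\nabla_x+\sum_i\Theta\,\partial_{\theta_i}\Big)c=\Gamma-\Big(mn-w*\rho+\sum_i\partial_\theta\Theta\Big)c .
\end{equation}

\begin{definition}\label{reg}
A solution of \eqref{kin} is \emph{regular} on $[0,T]$ if it is Lipschitz for each $m$, positive for $t>0$, and if for some $\eta,L>0$
\begin{equation}\label{regb}
|\nabla_xc|\le Lmc,\qquad |\partial_{\theta_i}c|\le Lc,\qquad \sup_{t,x}\int e^{\eta m}c\,d\lambda\le L .
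\end{equation}
\end{definition}

We fix Borel versions of the derivatives which satisfy \eqref{regb} everywhere. Integrating \eqref{kin} against $1$ and against $m$ gives
\begin{equation}\label{moments}
\frac d{dt}\int n\,dx=-\int n\rho\,dx,\qquad \partial_t\rho+\dv\int m(\bar v+u)c\,d\lambda=0 .
\end{equation}
Outside Section \ref{s4}, $c$ is a regular solution on $[0,T]$, and constants denoted by $C$ depend only on $W,v,\kappa,T,\eta,L$.

\subsection{Basic tools for Poisson configurations}
A \emph{configuration} is a finite set $\X=\{z_a\}$ of clusters. We associate with it the measures
\[
g^\X=\frac1N\sum_a\sum_{i\in a}\delta_{(x_a,\theta_i)},\qquad \mu=\frac1N\sum_am_a\delta_{x_a}.
\]
We write $\X_t$ for the configuration of the particle system, and $G_t$ for the law of the Poisson process with intensity $Nc(t,z)\,dz$.

To obtain estimates under $G_t$, we give each cluster an independent label $\sigma_a$, uniform in $[0,1]$, and reveal the clusters in the order of their labels. This produces a Poisson process $\Pi$ with intensity $Nc\,d\sigma\,dz$. We denote by $\tP$ the difference between $\Pi$ and its intensity.

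\begin{lemma}\label{bern}
Let $\Psi_\sigma(z)$ and $\phi_\sigma(x)$ be predictable, with $|\Psi_\sigma(z)|\le m\,\phi_\sigma(x)$, and let $q,b_2,b_\infty>0$. Outside an event of probability $2e^{-q}$, the bounds
\[
\sup_\sigma N\|\phi_\sigma\|_2^2\le b_2^2,\qquad \sup_\sigma\|\phi_\sigma\|_\infty\le b_\infty
\]
imply
\[
\sup_\sigma\Big|\int_{[0,\sigma]}\Psi\,d\tP\Big|\le C\big(b_2\sqrt q+b_\infty q\big).
\]
\end{lemma}

\begin{proof}
Setting $\Psi_\sigma=0$ when one of the two bounds fails at $\sigma$, we may assume that they always hold. Let $M_\sigma$ be the integral and $\tau=\min(\eta/2b_\infty,\sqrt q/b_2)$. The process
\[
\exp\Big(\tau M_\sigma-N\int_0^\sigma\!\!\int(e^{\tau\Psi}-1-\tau\Psi)\,c\,dz\,d\sigma'\Big)
\]
is a positive supermartingale. The integrand is at most $\tau^2\phi^2m^2e^{\eta m/2}c$, so by \eqref{regb} the subtracted term is at most $C\tau^2b_2^2\le Cq$. The maximal inequality gives $\sup M\le Cq/\tau$ with probability at least $1-e^{-q}$. The same applies to $-M$.
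\end{proof}

\section{Mean-field limit through collisions}\label{s3}

We postpone the construction of regular solutions and state the main result.

\begin{theorem}\label{main}
Let $c$ be a regular solution of \eqref{kin} on $[0,T]$. The particle system is almost surely well defined on $[0,T]$. There are $C,N_0$ such that, for $N\ge N_0$, $\log N\le p\le N^{1/5}$ and $t\in[0,T]$, every Borel set $\cB$ of configurations satisfies
\begin{equation}\label{dom}
\PP(\X_t\in\cB)\le e^{-p}+e^{Cp}\,G_t(\cB).
\end{equation}
In particular, for every Borel function $\varphi$ with $|\varphi(z)|\le m$,
\begin{equation}\label{lln}
\PP\bigg(\Big|\frac1N\sum_{z\in\X_t}\varphi(z)-\int\varphi\,c(t)\,dz\Big|>C\sqrt{\frac pN}\bigg)\le2e^{-p}.
\end{equation}
\end{theorem}

\begin{remark}
With $p=\log N$, \eqref{dom} transfers to the particle system every property which fails for the Poisson process with probability at most $N^{-C-1}$. Taking $\varphi=1$ in \eqref{lln} and using \eqref{moments}, we see that the number of collisions is of order $N$.
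\end{remark}

We first introduce the quantities which appear in the proof. For a time $t$ and a configuration $\X$, let $g'=g^\X-g$ and $\mu'=\mu-\rho$. The fluctuations of the field are
\[
e=K*\mu',\qquad e_a=\frac1N\sum_{b\ne a}m_bK(x_a-x_b)-u(x_a),
\]
so that \eqref{clusters} reads $\dot x_a=\bar v_a+u(x_a)+e_a$. For a bounded vector field $\psi(z)$ we define
\[
\cD=\sum_am_a|e_a|^2,\qquad Q[\psi]=\sum_am_a\psi(z_a)\cdot e_a-N\int m\,\psi\cdot e\,c\,dz .
\]
We only need the two fields $\psi_1=m^{-1}\nabla_x\log c$ and $\psi_2=\bar v+u$. The smooth interactions enter through
\[
R=\sum_a\Upsilon(z_a)-N\int\Upsilon c\,dz,\qquad
\Upsilon=w*\mu'-\sum_{i=1}^m\big(\Theta[g']\,\partial_{\theta_i}\log c+\partial_\theta\Theta[g']\big),
\]
where the $i$-th term is evaluated at $(x,\theta_i)$.

For small $r>0$, let $W^r$ be obtained from $W$ by replacing $\log|x|$ with $\log r+(|x|^2-r^2)/2r^2$ on $\{|x|<r\}$, and let $K^r=-\nabla W^r$. Then $W^r\in C^{1,1}$ is nondecreasing in $r$, $K^r(0)=0$, and
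\begin{equation}\label{Kr}
|K^r|\le\frac C{\max(|x|,r)},\qquad |\nabla K^r|\le\frac C{r^2},\qquad |K-K^r|\le\frac{\mathbf 1_{|x|<r}}{|x|}.
\end{equation}
The modulated energy, \emph{including the diagonal}, is
\[
\cF^r=-\frac N2\iint W^r(x-y)\,\mu'(dx)\,\mu'(dy).
\]

The proof of Theorem \ref{main} has three steps.
\begin{itemize}
\item In Step A, we show that the law of $\X_t$, weighted by $e^{-A_t}$, is dominated by $3\sqrt N\,G_t$. Here $A_t$ is the time integral of $-Q[\psi_1]+R+O(1)$.
\item In Step B, we show that, under $G_t$ and with probability $1-e^{-q}$, both $Q$ and $R$ are $O(q+\sqrt{q\cD})$, while $\cF^r=O(q+\log(1/r))$.
\item In Step C, we bound the time integral of $\cD$ by the variation of $\cF^r$, and close the estimate on $A_t$.
\end{itemize}

\subsection*{Step A. Comparison with the Poisson process}
On configurations made of $N$ agents, set
\[
U=-Q[\psi_1]+R+R_0,\qquad R_0=-w(0)-\frac1N\sum_i\partial_{\theta'}\kappa(0,\theta_i,\theta_i),
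\]
and let $A_t=\int_0^tU(s,\X_s)\,ds$. Note that $|R_0|\le C$.

\begin{proposition}\label{FK}
Almost surely, the collisions in $[0,T]$ are binary and occur at distinct times, and the velocities and $U$ are integrable in time. For every $t\in[0,T]$ and every Borel function $\zeta\ge0$,
\begin{equation}\label{fk}
\EE\big[e^{-A_t}\zeta(\X_t)\big]\le3\sqrt N\int\zeta\,dG_t .
\end{equation}
\end{proposition}

\begin{proof}
Given a partition $\cP$ of $\{1,\dots,N\}$ into clusters, the state of the system is $y=((x_a)_{a\in\cP},(\theta_i)_{i\le N})$, with distinct positions. Let $B(y)$ be the vector field of the dynamics. As $K$ has divergence $-w$ away from the origin,
\begin{equation}\label{divB}
\dv B=-\sum_a(w*\mu)(x_a)+\sum_i\partial_\theta\Theta[g^\X](X_i,\theta_i)-R_0,
\end{equation}
which is bounded for fixed $N$.

\emph{Collisions.} Here constants may depend on $N$. Let $\delta_2(y)$ be the second smallest of the distances $|x_a-x_b|$ over unordered pairs, with $\delta_2=1$ if there are fewer than three clusters. The set $\{\delta_2\le2r\}$ has measure $O(r^4)$, and the integral of $|B|$ over it is $O(r^3)$. An orbit going from $\delta_2=2r$ to $\delta_2=r$ has length at least $r/2$ in this set. By \eqref{divB}, the flow carries Lebesgue measure to a bounded density. Markov's inequality then shows that the initial points whose orbit reaches $\{\delta_2\le r\}$ before time $T$ have measure $O(r^2)$.

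So $\delta_2$ is bounded below along almost every orbit. If such an orbit ends at a time $t_*\le T$, then \eqref{fall} applies to exactly one pair. Its distance is comparable to $(t_*-t)^{1/2}$, so $B$ and $U$ are integrable up to $t_*$, and the orbit ends in a binary collision.

\emph{The reference density.} Put
\[
\G_t(y)=e^{-N\int n}\prod_{a\in\cP}Nc(t,z_a),\qquad S=\sum_{a\in\cP}\frac{\Gamma}{c}(t,z_a).
\]
Counting partitions shows that, on configurations of $N$ agents, $G_t$ is the image of the measure $\frac1{N!}\sum_\cP\G_t\,dy$. The initial law has density $e^NN^{-N}\G_0\le C_N\G_0$, where $C_N=3\sqrt N/N!$. We claim that, almost everywhere,
\begin{equation}\label{super}
(\partial_t+B\cdot\nabla)\log\G+\dv B+U=S .
\end{equation}
Indeed, \eqref{kin2} and \eqref{moments} give
\begin{align*}
(\partial_t+B\cdot\nabla)\log\G={}&S-N\int n\,d\mu'+\sum_a\big(w*\rho+e_a\cdot\nabla_x\log c\big)(z_a)\\
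&+\sum_i\big(\Theta[g']\,\partial_{\theta_i}\log c-\partial_\theta\Theta\big).
\end{align*}
Adding \eqref{divB}, the first two terms of \eqref{super} sum to
\[
S-N\int n\,d\mu'+\sum_ae_a\cdot\nabla_x\log c(z_a)-\sum_a\Upsilon(z_a)-R_0 .
\]
Now \eqref{super} follows from two integrations by parts:
\[
\int m\psi_1\cdot e\,c\,dz=\int e\cdot\nabla n=\int n\,d\mu'+\int n\,w*\mu',\qquad
\int\Upsilon c\,dz=\int n\,w*\mu' .
\]

\emph{Induction on the number of collisions.} Let $\tau_j$ be the time of the $j$-th collision, with $\tau_0=0$. All laws below are weighted by $e^{-A}$, taken at the relevant time. We prove two statements for each partition with $N-j$ clusters:
\begin{itemize}
\item[(S$_j$)] for $j\ge1$, the law of $(\tau_j,y(\tau_j))$ on $\{\tau_j\le T\}$ has a density bounded by $C_NS\G$;
\item[(L$_j$)] for each $t$, the law of $y(t)$ on $\{\tau_j\le t<\tau_{j+1}\}$ has a density bounded by $C_N\G_t$.
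\end{itemize}
The absolute continuity in (S$_j$) allows us to apply the first part of the proof after each collision. Summing (L$_j$) over all partitions gives \eqref{fk}.

Let $y(s)$, $s\le t$, be the backward orbit of a point $y$. By Fubini's theorem and \eqref{super}, for almost every $y$ the function
\[
h(s)=\G_s(y(s))\exp\Big(-\int_s^t(U+\dv B)\Big)
\]
satisfies $h'=Sh$. When $j=0$ we have $S=0$, and the density in (L$_0$) is at most $C_Nh(0)=C_N\G_t(y)$. When $j\ge1$, (S$_j$) bounds the density in (L$_j$) by
\[
C_N\int Sh\,ds\le C_Nh(t)=C_N\G_t(y).
\]

It remains to deduce (S$_{j+1}$) from (L$_j$). Let $\zeta(s,y)\ge0$ be continuous. Let $y^{ab}$ denote the state in which $a$ and $b$ are merged at the point $x_a$. By \eqref{fall}, a colliding pair spends a time $(1+o(1))\pi r^2N/(m_a+m_b)$ within distance $r$ just before it collides. Hence, on $\{\tau_{j+1}\le T\}$, the quantity $e^{-A}\zeta$ at time $\tau_{j+1}$ is at most
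\[
\liminf_{r\to0}\int_{\tau_j}^{\tau_{j+1}}e^{-A_s}\sum_{\{a,b\}}\frac{m_a+m_b}{N}\,\frac{\mathbf 1_{|x_a-x_b|\le r}}{\pi r^2}\,\zeta(s,y^{ab}(s))\,ds .
\]
We take expectations, and use Fatou's lemma, (L$_j$) and the continuity of $\G$. For a given merged partition, each splitting of a cluster of type $\alpha$ into $\{\beta,\gamma\}$ contributes the density
\[
C_N\frac mN\,\frac{Nc(\beta)\,Nc(\gamma)}{Nc(\alpha)}\,\G .
\]
These contributions add up to $C_NS\G$.
\end{proof}

\subsection*{Step B. Estimates for the Poisson process}

\begin{proposition}\label{static}
Let $N$ be large, $\log N\le q\le N^{1/4}$, $0<r\le1/N$ and $t\in[0,T]$. With $G_t$-probability at least $1-e^{-q}$,
\begin{equation}\label{st}
|Q[\psi_1]|+|Q[\psi_2]|+|R|\le C\big(q+\sqrt{q\cD}\big),\qquad |\cF^r|\le C\big(q+\log(1/r)\big).
\end{equation}
\end{proposition}

\begin{proof}
We apply Lemma \ref{bern} at most $CN^4$ times, with $10q$ in place of $q$. The exceptional events then have total probability at most $e^{-q}/2$, and we discard them without further mention.

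Let $\ell=q/N$. We denote by $g'_\sigma$ and $\mu'_\sigma$ the measures built from the clusters with labels at most $\sigma$, minus $\sigma g$ and $\sigma\rho$ respectively. We put $e^\ell_\sigma=K^\ell*\mu'_\sigma$ and $e^\ell=e^\ell_1$.

\emph{Linear functionals.} By \eqref{regb}, all sizes are at most $C_0q$ outside an event of probability $e^{-q}/2$. Lemma \ref{bern} with $\Psi=m$ and with $\Psi=m^2\mathbf 1_{m\le C_0q}$ gives
\begin{equation}\label{b1}
\sup_\sigma|\mu'_\sigma(\T^2)|\le C\sqrt{q/N},\qquad \sum_am_a^2\le CN .
\end{equation}
For fixed $x$, $Ne^\ell_\sigma(x)$ is the integral of $mK^\ell(x-\cdot)$ against $\tP$. By \eqref{Kr} we may take $b_2^2=CN\log N$ and $b_\infty=C/\ell$, which gives $|e_\sigma^\ell(x)|\le C$. We do this on a grid of mesh $N^{-2}$, and use that $e^\ell_\sigma$ is $CN^2$-Lipschitz. Treating the smooth kernels in the same way on a grid of mesh $N^{-1}$, we obtain, for all $\sigma$,
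\begin{equation}\label{b2}
\|e^\ell_\sigma\|_\infty\le C,\qquad
\|w*\mu'_\sigma\|_\infty+\|\Theta[g'_\sigma]\|_\infty+\|\partial_\theta\Theta[g'_\sigma]\|_\infty\le C\sqrt{q/N}.
\end{equation}

\emph{The $L^2$ norm of the field.} The process $Z_\sigma=N\|e^\ell_\sigma\|_2^2$ satisfies
\[
Z_\sigma=-2\int_{[0,\sigma]}m\,(K^\ell*e^\ell_{\sigma'-})(x)\,d\tP+\frac{\|K^\ell\|_2^2}{N}\sum_{\sigma_a\le\sigma}m_a^2,
\]
where the convolution includes a scalar product. The last term is at most $C\log N\le Cq$. Stop the process at the first time when $Z>C_1q$. Since $\|K^\ell\|_1\le C$, Lemma \ref{bern} applies up to that time with $b_2^2=CC_1q$ and $b_\infty=C$. It gives $Z\le C(1+\sqrt{C_1})q$. For $C_1$ large the process is thus never stopped, and
\begin{equation}\label{b3}
\sup_\sigma N\|e^\ell_\sigma\|_2^2\le Cq .
\end{equation}

\emph{Quadratic functionals.} Let $Q^\ell[\psi]$ be defined like $Q[\psi]$, with $e^\ell$ and $e^\ell(x_a)$ in place of $e$ and $e_a$. Each of $Q^\ell[\psi]$, $R$ and $\cF^\ell$ has the form $N^{-1}\iint k(z,z')\,\tP(d\sigma\,dz)\,\tP(d\sigma'dz')$. We split it into the regions $\sigma'<\sigma$, $\sigma'>\sigma$ and $\sigma'=\sigma$.

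The last part is $N^{-1}\sum_ak(z_a,z_a)=O(\log N)$, by \eqref{b1}. The second part has the same law as the first, by the symmetry $\sigma\mapsto1-\sigma$. The first part is an integral as in Lemma \ref{bern}, where $\phi_\sigma$ is a constant multiple of, respectively,
\[
|e^\ell_{\sigma-}|,\qquad
\|w*\mu'_{\sigma-}\|_\infty+\|\Theta[g'_{\sigma-}]\|_\infty+\|\partial_\theta\Theta[g'_{\sigma-}]\|_\infty,\qquad
|W^\ell*\mu'_{\sigma-}| .
\]
The function $W^\ell*\mu'_\sigma$ has gradient $-e^\ell_\sigma$, and its mean is controlled by \eqref{b1}. By \eqref{b2}, \eqref{b3} and Poincar\'e's inequality, we can take $b_2^2=Cq$ and $b_\infty=C$ in all three cases. Hence
\begin{equation}\label{b4}
|Q^\ell[\psi_1]|+|Q^\ell[\psi_2]|+|R|+|\cF^\ell|\le Cq .
\end{equation}

\emph{Close pairs.} Define
\[
s_a=\frac1N\sum_{b\ne a}m_b\frac{\mathbf 1_{|x_a-x_b|<\ell}}{|x_a-x_b|},\qquad Y=\sum_am_a\min(1,s_a).
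\]
We have $Y\le Y^-+Y^+$, where $Y^-$ and $Y^+$ are defined by keeping in $s_a$ only the clusters with smaller and larger labels, respectively. They have the same law. Moreover $Y^-=\int m\phi_\sigma(x)\,d\Pi$ for a predictable $\phi$ with $0\le\phi\le1$ and $N\|\phi_\sigma\|_1\le CN\ell=Cq$. The integral of $m\phi$ against the intensity is at most $Cq$, and so is its integral against $\tP$ by Lemma \ref{bern}. Therefore
\begin{equation}\label{b5}
Y\le Cq .
\end{equation}

\emph{Conclusion.} By \eqref{Kr}, $\|e-e^\ell\|_1\le C\ell$ and $|e_a-e^\ell(x_a)|\le s_a+C\ell$. When $s_a>1$ we use instead $|e_a-e^\ell(x_a)|\le|e_a|+C$, from \eqref{b2}. The clusters with $s_a>1$ have total size at most $Y$. The Cauchy--Schwarz inequality thus gives
\[
|Q[\psi_k]-Q^\ell[\psi_k]|\le C\big(N\ell+Y+\sqrt{Y\cD}\big),\qquad k=1,2 .
\]
Together with \eqref{b4} and \eqref{b5}, this proves the first estimate in \eqref{st}.

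For the second, we use $0\le W^\ell-W^r\le C\log(1/r)\mathbf 1_{|x|<\ell}$. It yields
\[
|\cF^r-\cF^\ell|\le C\log(1/r)\Big(N\ell^2+\frac1N\sum_am_a^2+\frac{M^2}N\Big),
\]
where $M$ is the total size of the clusters having a neighbour within distance $\ell$. Such clusters satisfy $s_a\ge1/q$, so $M\le qY\le Cq^2$. As $q^4\le N$, the bracket is bounded.
\end{proof}

\subsection*{Step C. Energy dissipation and conclusion}
The measure $\mu$ has no jump at a collision. Hence $t\mapsto\cF^r(t,\X_t)$ is absolutely continuous. With $e^r=K^r*\mu'$, \eqref{moments} gives
\begin{equation}\label{dF}
\frac{d\cF^r}{dt}=\sum_am_a\,e^r(x_a)\cdot\dot x_a-N\int m\,\psi_2\cdot e^r\,c\,dz .
\end{equation}

Let $\cB_t$ be the set of configurations for which \eqref{st} fails, or in which two clusters are within distance $r$. We call $t$ \emph{good} if $\X_t\notin\cB_t$, and \emph{bad} otherwise. At a good time, $e^r(x_a)=e_a+O(r)$ and $\|e^r-e\|_1\le Cr$. So \eqref{dF} and \eqref{st} yield
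\begin{equation}\label{good}
\begin{aligned}
\frac{d\cF^r}{dt}&\ge\cD+Q[\psi_2]-CNr-Cr\sqrt{N\cD}\ge\frac\cD2-Cq,\\
|U|&\le C\big(q+\sqrt{q\cD}\big).
\end{aligned}
\end{equation}

At a bad time we use a crude bound. For configurations of $N$ agents let
\[
V=N\Big(1+\sum_{a\ne b}\frac1{|x_a-x_b|}+\sum_{a,b,b'\ \mathrm{distinct}}\frac1{|x_a-x_b|\,|x_a-x_{b'}|}\Big),
\]
and let $V=0$ otherwise. Expand the first sum in \eqref{dF}. The only terms not obviously bounded by $CV$ are the positive multiples of $(K^r\cdot K)(x_a-x_b)$. The singular parts of $K^r$ and $K$ point in the same direction, so $K^r\cdot K\ge-C/|x|$. Thus, at almost every time,
\begin{equation}\label{bad}
\frac{d\cF^r}{dt}\ge-CV,\qquad |U|+\sum_am_a|\dot x_a|\le CV .
\end{equation}
The sum defining $V$ has at most $2N^3$ terms, and $|x|^{-3/2}$ is integrable. H\"older's inequality and the formula for the factorial moments of a Poisson process give $\int V^{3/2}dG_t\le CN^6$.

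\begin{proposition}\label{boot}
For $N$ large and $\log N\le p\le N^{1/5}$, with probability at least $1-e^{-p}$,
\begin{equation}\label{bootb}
\sup_{[0,T]}A\le Cp,\qquad
\int_s^t\sum_am_a|\dot x_a|\le CN(t-s)+Cp\quad\text{for all }0\le s<t\le T .
\end{equation}
\end{proposition}

\begin{proof}
Fix an interval $[t_0,t_0+\delta]\subset[0,T]$ with $\delta\le1$, and a number $h$ with $12\log N\le h\le N^{1/4}/20$. Choose
\[
q=20h,\qquad r=e^{-10h},\qquad \tau=\inf\{t:A_t\ge2h\}\wedge(t_0+\delta).
\]
Then $G_t(\cB_t)\le e^{-q}+CN^2r^2\le CN^2e^{-20h}$. By \eqref{fk} and H\"older's inequality,
\[
\EE\int_0^\tau V\,\mathbf 1_{\{t\text{ bad}\}}\,dt\le C\sqrt N\,e^{2h}\,N^4\big(N^2e^{-20h}\big)^{1/3}\le e^{-4h}.
\]
Hence, outside an event of probability $e^{-4h}$,
\begin{equation}\label{badsmall}
\int_0^\tau V\,\mathbf 1_{\{t\text{ bad}\}}\,dt\le1 .
\end{equation}

Assume \eqref{badsmall} and $\sup_{[0,t_0]}A\le h$, so that $\tau>t_0$. Let $I$ be the set of good times in $[t_0,\tau]$. For $s_0<s_1$ in $I$, the estimates \eqref{good}, \eqref{bad} and \eqref{badsmall} give
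\[
\frac12\int_{I\cap[s_0,s_1]}\cD\le\cF^r(s_1)-\cF^r(s_0)+Cq\delta+C\le Ch,
\]
because \eqref{st} holds at $s_0$ and at $s_1$. Letting $s_0$ and $s_1$ tend to the ends of $I$, we get $\int_I\cD\le Ch$. Consequently
\[
\int_{t_0}^\tau|U|\le Cq\delta+C\Big(q\delta\int_I\cD\Big)^{1/2}+C\le C_2\sqrt\delta\,h+C_2,
\]
where $C_2$ does not depend on $\delta$, $h$ or $N$.

We now fix $\delta=T/J$, with $J$ an integer so large that $C_2\sqrt\delta\le1/2$. For large $N$ the right-hand side is then smaller than $h$. Thus $\tau=t_0+\delta$ and $\sup_{[0,t_0+\delta]}A\le2h$. Moreover, $\sum_am_a|\dot x_a|$ is at most $CN+\cD$ at good times and $CV$ at bad times. This gives the second bound of \eqref{bootb} on $[t_0,t_0+\delta]$, with $h$ in place of $p$.

We apply this successively with $t_0=j\delta$ and $h=12\cdot2^jp$, for $0\le j<J$. The total exceptional probability is at most $Je^{-48p}\le e^{-p}$.
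\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal E$ be the event \eqref{bootb}. By Proposition \ref{FK},
\begin{equation}\label{domE}
\PP(\mathcal E\cap\{\X_t\in\cB\})\le e^{Cp}\,\EE\big[e^{-A_t}\mathbf 1_\cB(\X_t)\big]\le e^{C_3p}\,G_t(\cB).
\end{equation}
This proves \eqref{dom}. For \eqref{lln}, apply Lemma \ref{bern} with $\Psi=\varphi$, $\phi=1$ and $q=(C_3+2)p$.
\end{proof}

\begin{remark}
The scale $r$ has to be exponentially small in $h$, so that close encounters remain negligible after multiplication by the weight $e^{2h}$. The self-energy of the clusters is then of order $\log(1/r)\sim h$, which can be absorbed. In dimension $d\ge3$ it would involve $r^{2-d}$, and the argument does not close.
\end{remark}

\section{Existence of regular solutions}\label{s4}

Theorem \ref{main} implies that a regular solution is unique, since it is the limit of the particle system. We now construct such solutions. If
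\begin{equation}\label{iso}
\iint\kappa(x,\theta,\theta')\,dx\,d\theta'=0\quad\text{for all }\theta,
\end{equation}
as in \eqref{vicsek}, then the datum $f^0=1$ gives the explicit global solution
\begin{equation}\label{hom}
c^*=e^{-t}(mb)^{m-1}e^{-mb},\qquad b=1-e^{-t}.
\end{equation}
It has $\rho=1$, $n=e^{-t}$ and $\Theta=0$. This is the classical solution for the additive kernel \cite{Ald}. Since $be^{1-b}<1$, it is regular on every bounded interval.

\begin{theorem}\label{exist}
\emph{(i)} For every probability density $f^0$ such that $\log f^0$ is Lipschitz, \eqref{kin} has a regular solution on some interval $[0,T]$ with $T>0$.

\emph{(ii)} Assume \eqref{iso}. For every $T>0$ there is $\varepsilon>0$ such that this solution is regular on $[0,T]$ whenever $\|\log f^0\|_{W^{1,\infty}}\le\varepsilon$.
\end{theorem}

\begin{proof}
We use a fixed point on the fields $H=(\rho,n,\Theta)$. For $j=0,1$, let
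\[
\|H\|_j=\|\rho\|_{W^{j,\infty}}+\|n\|_{W^{j,\infty}}+\|\Theta\|_{W^{j+1,\infty}},\qquad H^*=(1,e^{-t},0).
\]
Since $K\in L^1$, the field $u=K*\rho$ satisfies $\|u\|_{W^{j,\infty}}\le C\|H\|_j$.

Let $H$ be given, continuous in time for $\|\cdot\|_0$, with $\|H\|_1\le\Lambda$. The system \eqref{kin2} is then triangular in $m$. Iterating Duhamel's formula along characteristics, we find
\begin{equation}\label{tree}
\begin{aligned}
c(t,x,\alpha)=\int&\prod_{i=1}^mf^0(\xi_i(0),\vartheta_i(0))\\
&\times\exp\Big(-\int_0^t\sum_{i=1}^m\Big(n-\frac{w*\rho}{m_i}+\partial_\theta\Theta\Big)(s,\xi_i,\vartheta_i)\,ds\Big)\,\omega(d\mathsf T).
\end{aligned}
\end{equation}
Here $\mathsf T$ is a history of binary splittings, which leads from the single block $\{1,\dots,m\}$ at time $t$ to singletons at time $0$. The block containing $i$ at time $s$ has size $m_i(s)$. The paths end at $(\xi_i,\vartheta_i)(t)=(x,\theta_i)$ and solve
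\[
\dot\xi_i=u(\xi_i)+\frac1{m_i}\sum_{j\text{ in the block of }i}v(\vartheta_j),\qquad \dot\vartheta_i=\Theta(\xi_i,\vartheta_i).
\]
The measure $\omega$ is Lebesgue measure on the splitting times, multiplied by the sizes of the blocks which split. Its total mass is $(mt)^{m-1}$. This follows by induction from Abel's identity
\[
\sum_{k=1}^{m-1}\binom mk k^{k-1}(m-k)^{m-k-1}=2(m-1)m^{m-2}.
\]
In particular,
\begin{equation}\label{e1}
0<c\le\big(\|f^0\|_\infty e^{C\Lambda t}\big)^m(mt)^{m-1}\qquad\text{for }t>0 .
\end{equation}

Consider two families of paths with the same history $\mathsf T$, driven by $H$ and $\tilde H$. Averaging over blocks is a contraction in $\ell^1$. Therefore $\Delta=\sum_i(|\xi_i-\tilde\xi_i|+|\vartheta_i-\tilde\vartheta_i|)$ satisfies
\[
|\dot\Delta|\le C(1+\Lambda)\Delta+Cm\|H-\tilde H\|_0 .
\]
We insert this into the logarithm of the positive integrand of \eqref{tree}. Varying first the end points and then the fields, we obtain
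\begin{align}
\frac{|\nabla_x\log c|}m+\max_i|\partial_{\theta_i}\log c|&\le Ce^{C(1+\Lambda)t}\Big(\|\nabla\log f^0\|_\infty+\int_0^t\|H-H^*\|_1\Big),\label{e2}\\
|\log(c/\tilde c)|&\le C_{\Lambda,T,f^0}\,m\int_0^t\|H-\tilde H\|_0 .\label{e3}
\end{align}
Let $\mathcal M(H)$ be the fields generated by $c$.

For (i), we work in the ball $\|H\|_1\le\Lambda$. For $T$ small depending on $\Lambda$ and $f^0$, \eqref{e1} shows that $\int e^mc\,d\lambda$ is bounded, and that the sizes $m\ge2$ contribute $O(T)$ to it. With \eqref{e2}, we get
\[
\|\mathcal M(H)\|_1\le C\|f^0\|_\infty\big(1+\|\nabla\log f^0\|_\infty\big)+o(1)\qquad\text{as }T\to0 .
\]
The ball is thus invariant if we choose $\Lambda$ large and then $T$ small.

For (ii), let $\beta(t)=\varepsilon+\int_0^t\|H-H^*\|_1$. For $f^0=1$ and $H=H^*$, the integrand in \eqref{tree} does not depend on the paths. Hence $|\log(c/c^*)|\le Cm\beta$. Suppose that $\|H-H^*\|_1\le1$, and that $\beta$ is small depending on $T$. Then $c$ has a bounded exponential moment, and \eqref{e2} gives $\|\mathcal M(H)-H^*\|_1\le C_T\beta(t)$. The set
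\[
\|H(t)-H^*(t)\|_1\le2C_T\,\varepsilon\,e^{2C_Tt}
\]
is therefore invariant for small $\varepsilon$.

In both cases, \eqref{e3} and the inequality $|c-\tilde c|\le(c+\tilde c)|\log(c/\tilde c)|$ give
\[
\|\mathcal M(H)-\mathcal M(\tilde H)\|_0\le C\int_0^t\|H-\tilde H\|_0 .
\]
So $\mathcal M$ is a contraction for an exponentially weighted supremum of $\|\cdot\|_0$, and the invariant sets are complete for this norm. The fixed point solves \eqref{kin2}. It satisfies \eqref{regb} by \eqref{e2} and the moment bounds, and it is Lipschitz in time by the equation.
\end{proof}

\section{Propagation of chaos and failure of the Vlasov equation}\label{s5}

We return to the agents themselves, and to their empirical measure
\[
g^N_t=\frac1N\sum_{i=1}^N\delta_{(X_i(t),\theta_i(t))}.
\]
We denote by $d_1$ the Wasserstein distance of order one on $\T^2\times\T$.

\begin{theorem}\label{chaos}
Under the assumptions of Theorem \ref{main}, for $N$ large,
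\begin{equation}\label{w1}
\PP\Big(\sup_{t\in[0,T]}d_1(g^N_t,g_t)>CN^{-1/3}\Big)\le2e^{-N^{1/5}} .
\end{equation}
Moreover, for $k\le N$, $t\in[0,T]$ and Borel functions $\phi_1,\dots,\phi_k$ bounded by one,
\begin{equation}\label{marg}
\Big|\EE\prod_{j=1}^k\phi_j(X_j(t),\theta_j(t))-\prod_{j=1}^k\int\phi_j\,g_t\Big|\le C\Big(k\sqrt{\frac{\log N}N}+\frac{k^2}N\Big).
\end{equation}
\end{theorem}

The rate in \eqref{w1} cannot be improved, because $N$ atoms cannot approximate a bounded density in dimension three at a better order.

\begin{proof}
By exchangeability, the expectation in \eqref{marg} equals $\EE\prod_j\int\phi_j\,dg^N_t$ up to $O(k^2/N)$. We apply \eqref{lln} to each factor, with $p=\log N$ and $\varphi=\sum_i\phi_j(x,\theta_i)$.

For \eqref{w1}, take $p=N^{1/5}$. Let $\mathcal Q_l$ be the partition of $\T^3$ into $8^l$ dyadic cubes, and choose $l_*$ with $8^{l_*}\le N<8^{l_*+1}$. The standard dyadic bound (see \cite{FG}) is
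\[
d_1(g^N_t,g_t)\le C2^{-l_*}+C\sum_{l\le l_*}2^{-l}D_l,\qquad D_l=\sum_{E\in\mathcal Q_l}|g^N_t(E)-g_t(E)| .
\]
Each $D_l$ is a maximum of $2^{8^l}$ linear functionals, with test functions bounded by one. We apply Lemma \ref{bern} to each of them with $q=(C_3+3)p+8^l$, and then use \eqref{domE}. On the event $\mathcal E$, outside a set of probability $e^{-p}$, we obtain
\[
D_l\le C\sqrt{(p+8^l)/N}\qquad\text{for all }l\le l_*\text{ and all }t\in\{jT/N:0\le j\le N\}.
\]
Summing over $l$ gives $d_1(g^N_t,g_t)\le CN^{-1/3}$ at these times.

On $\mathcal E$, \eqref{bootb} and the boundedness of $\kappa$ imply $d_1(g^N_s,g^N_t)\le C|t-s|+Cp/N$. The curve $g_t$ is Lipschitz for $d_1$, by equation \eqref{geq} below. This extends the bound to all times.
\end{proof}

We finally identify the equation satisfied by $g$. Collisions conserve $\sum_i\phi(x,\theta_i)$, so \eqref{kin} gives
\begin{equation}\label{geq}
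\partial_tg+\dv_x\big((v(\theta)+u)g\big)+\partial_\theta(\Theta g)=-\dv_x\mathcal J,
\end{equation}
where
\[
\mathcal J(t,x,\theta)=\sum_{m\ge2}\frac1{(m-1)!}\int\big(\bar v-v(\theta)\big)\,c(t,x,\theta,\theta_2,\dots,\theta_m)\,d\theta_2\cdots d\theta_m .
\]

\begin{corollary}\label{fail}
Assume that the divergence in $x$ of
\[
\mathcal J_0(x,\theta)=f^0(x,\theta)\int\big(v(\theta')-v(\theta)\big)f^0(x,\theta')\,d\theta'
\]
does not vanish identically. Then there is no interval $[0,t_0]$, $t_0>0$, on which $g^N$ converges in probability to a solution of the Vlasov equation \eqref{vlasov}. For the model \eqref{vicsek}, this applies to every nonconstant datum of the form $f^0=\rho^0(x)$.
\end{corollary}

\begin{proof}
By Theorems \ref{exist} and \ref{chaos}, $g^N$ converges to $g$ on some initial interval. By \eqref{tree},
\[
c(t,x,\theta,\theta')=2tf^0(x,\theta)f^0(x,\theta')+O(t^2),
\]
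and by \eqref{e1} the sizes $m\ge3$ contribute $O(t^2)$ to $\mathcal J$. Thus $\mathcal J=t\mathcal J_0+O(t^2)$. If $g$ solved \eqref{vlasov}, then \eqref{geq} would give $\dv_x\mathcal J=0$ for almost every small $t$, and hence $\dv_x\mathcal J_0=0$. In the example, $\dv_x\mathcal J_0=-v(\theta)\cdot\nabla(\rho^0)^2$, which does not vanish identically.
\end{proof}

\begin{remark}
Attraction alone produces alignment in the limit. If $\kappa=0$, testing \eqref{kin} against $m|\bar v|^2$ gives
\[
\frac d{dt}\int m|\bar v|^2c\,dz=-\frac12\iiint mm'|\bar v-\bar v'|^2\,c\,c'\,d\lambda\,d\lambda'\,dx .
\]
This is the dissipation law of the Cucker--Smale model with purely local communication, whereas \eqref{vlasov} conserves $\int|v(\theta)|^2f$. For the solution \eqref{hom}, the variance of the velocities decays exactly like $e^{-t}$.

When $v$ is constant, $\mathcal J$ vanishes, and $\rho$ solves the Newtonian aggregation equation in a moving frame. The collisions are then invisible in the density. This explains why they do not appear in the limit equation for agents without individual velocities.
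\end{remark}

\end{document}
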